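\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Bj}{\mathbf{j}}
\newcommand{\Bt}{\mathbf{t}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\BX}{\mathbf{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Square-free values of decomposable forms]{Square-free values of decomposable forms of degree beyond four times the rank}
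\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a decomposable form without repeated factors takes square-free values with the expected density if each irreducible factor, of degree $d$ and rank $r$, has $d\le 4.157\,r$. For factors in general position we reach $d<13r/3$, and $d\le 22r/5$ when $r$ is large. For $k$-free values the range is $d\le(4k-\log 4k-2+o(1))r$. The error term always saves a power, and in a wide range its exponent is best possible. This improves a theorem of Xiao, which treats forms in $n$ variables with non-zero discriminant and $d\le kn+2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the power-free values of \emph{decomposable forms}, that is, of forms $F\in\bZ[x_1,\dots,x_n]$, $n\ge2$, which are products of linear forms over $\bC$. For $k\ge2$ let
\[N_{F,k}(B)=\#\{\Bx\in\bZ^n: |\Bx|\le B,\ F(\Bx)\text{ is $k$-free}\},\]
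where $|\cdot|$ is the sup norm. Write $\rho_F(h)$ for the number of zeros of $F$ in $(\bZ/h\bZ)^n$, and set
\[C_{F,k}=\prod_p\left(1-\frac{\rho_F(p^k)}{p^{nk}}\right).\]
If $F$ has no repeated factor then this product converges, and it is positive unless some $p^k$ divides every value of $F$. It is conjectured that $N_{F,k}(B)\sim C_{F,k}(2B)^n$ for every polynomial without repeated factors. We first recall what is known.

In one variable, square-free values of cubics were treated by Erd\H{o}s \cite{Erd} and Hooley \cite{Hoo}. Browning \cite{Bro} proved the conjecture in degree $d$ for $k\ge(3d+1)/4$, and Lapkova and Xiao \cite{LX} carried this range over to any number of variables. A recent preprint of OpenAI \cite{OAI} reaches $k=d-2$ in one variable for all $d\ge4$, which includes square-free values of quartics. Results in all degrees, conditional on the $abc$-conjecture, are due to Granville \cite{Gra} and Poonen \cite{Poo}.

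For binary forms, Greaves \cite{Gre} obtained the range $d\le 2k+1$, as well as $d=6$ when $k=2$. Here $d$ is the largest degree of an irreducible factor. The determinant method later gave $k>7d/16$ (Browning \cite{Bro}) and $k>7d/18$ (Xiao \cite{X1}). In \cite{X2}, Xiao extended the work of Greaves to decomposable forms with non-zero discriminant, which means that any $n$ of the linear factors are linearly independent. He obtained the asymptotic formula for
\begin{equation}\label{xiao} d\le kn+2.\end{equation}

We define the \emph{rank} of a decomposable form to be the dimension of the space spanned by its linear factors. For $c>1$ let $y(c)$ be the unique solution $y>1$ of
\begin{equation}\label{ydef} 4y-2-\log\frac{y}{y-1}=c+\log(c-1),\end{equation}
and put $y(1)=1$. This is an increasing function of $c$. Our first result has no hypothesis on the discriminant.

\begin{theorem}\label{MT1}
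Let $k\ge2$, and let $F\in\bZ[x_1,\dots,x_n]$ be a decomposable form with no repeated factor. Suppose that each $\bQ$-irreducible factor of $F$, of degree $d$ and rank $r$ say, satisfies
\begin{equation}\label{cond} k>y(d/r).\end{equation}
Then there is a number $\delta>0$ such that
\begin{equation}\label{asym} N_{F,k}(B)=C_{F,k}(2B)^n+O_{F,k}(B^{n-\delta}).\end{equation}
\end{theorem}

Condition (\ref{cond}) says that $d<c_kr$, where
\[c_2=4.157\ldots,\qquad c_3=7.693\ldots,\qquad c_k=4k-\log 4k-2+o(1).\]
Since $c_k>k+1$, this contains the range (\ref{xiao}). For binary forms it gives square-free values up to degree $8$ and cube-free values up to degree $15$.

A decomposable form of rank $r$ is \emph{in general position} if any $r$ of its linear factors are linearly independent. For the forms considered in \cite{X2}, every irreducible factor is in general position and has rank $\min\{d,n\}$. In this setting we can go further.

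\begin{theorem}\label{MT2}
There is an absolute constant $r_0$ with the following property. For $k=2$, Theorem \ref{MT1} remains true if $F$ is also allowed to have irreducible factors in general position with
\begin{equation}\label{cond2} d<\frac{13r}{3},\qquad\text{or}\qquad d\le\frac{22r}{5}\ \text{ and }\ r\ge r_0.\end{equation}
\end{theorem}

For irreducible forms we can say much more about the error term.

\begin{theorem}\label{MT3}
Let $F$ be a $\bQ$-irreducible decomposable form of degree $d$ and rank $n$ in $n\ge3$ variables, and let $k>y(d/n)$. Then for all $\ep>0$,
\[N_{F,k}(B)=C_{F,k}(2B)^n+O_{F,k,\ep}\left(B^{n-1+\ep}+B^{ny(d/n)/k+\ep}\right).\]
\end{theorem}

When $C_{F,k}>0$ the exponent $n-1$ cannot be lowered, because $N_{F,k}(B)$ is constant between consecutive integers. The theorem attains it for all $d\le cn$, with any fixed $c<c_k$, once $n$ is large. For $k=2$ and $n\ge5$ it does so throughout the range (\ref{xiao}). The conjecture for decomposable forms of arbitrary degree remains open, and our estimates give nothing when $d\ge4kr$.

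We start from a factorization $L(\Bx)=\alpha\beta^k$ in a number field, as do Nair \cite{Nai}, Heath-Brown \cite{HB2}, Reuss \cite{Reu} and \cite{OAI}. We count its solutions by the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB1}. The use of many auxiliary primes, and the comparison of varieties attached to moduli which differ in a prime, are ideas of Salberger \cite{Sal}. The closest precursor of our Proposition \ref{det} is the affine counting theorem of \cite[Section 3]{OAI}, which bounds the number of points by weighted Hilbert functions of subvarieties.

The main new point is that we need not impose congruences on $\Bx$ at all. For fixed $\beta$ the equation is linear in $\alpha$ and $\Bx$, so polynomials in $\alpha$ and $\beta$ span a small space over the field of functions of $\beta$. It is therefore cheaper to localize $\beta$ alone. We do this to a different depth in each of $d$ directions, so that subvarieties of small dimension cost little. The subvarieties which arise are controlled by a subspace of maximal slope in the sense of Harder and Narasimhan \cite{HN}. To organize the quantifiers we use a generic point of an ultraproduct of finite sets, in the manner of Hrushovski \cite{Hru}.

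In Section \ref{Prelim} we state the counting estimate on which everything rests, and in Section \ref{Geom} we deduce the three theorems from it. Section \ref{Det} contains the determinant method. The counting estimate is proved for all forms in Section \ref{Slope}, and sharpened for forms in general position in Section \ref{General}.

\section{Preliminaries}\label{Prelim}

Implied constants may depend on $F$, $k$, $\ep$ and any other parameters fixed independently of $B$. An irreducible factor of $F$, of degree $d$ and rank $r$, is a rational multiple of $\Nm L(\Bx)$, where $L$ is a linear form over the integers $\cO_K$ of a number field $K$ of degree $d$. After a unimodular change of variables we have
\[L(\Bx)=\omega_1x_1+\dots+\omega_rx_r,\]
with $\omega_1,\dots,\omega_r$ linearly independent over $\bQ$. Except in Section \ref{Geom} we work with one such $L$, and $\Bx$ has $r$ coordinates. The conjugates of $L$ and of $\beta\in K$ are written $L_1,\dots,L_d$ and $\beta_1,\dots,\beta_d$. The $L_i$ span the space of all linear forms in $\Bx$.

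For $0<b<1/k$ we put
\[a=1-kb,\qquad \kappa=kb/a,\qquad\text{so that}\qquad a=\frac1{1+\kappa},\quad b=\frac{\kappa}{k(1+\kappa)}.\]
Given a non-zero polynomial $G$ with algebraic coefficients, let $\cM(B;b,G)$ be the set of $\beta\in\cO_K$ for which there exist $\alpha\in\cO_K$ and $\Bx\in\bZ^r$ with
\begin{equation}\label{eq} L_i(\Bx)=\alpha_i\beta_i^k\ne0\quad(1\le i\le d),\qquad G(\Bx)\ne0,\end{equation}
and $|\alpha_i|\le B^a$, $|\beta_i|\le B^b$ for all $i$. We call $\theta$ \emph{admissible at $b$} if for each $\ep>0$ there is a $G$ such that $\#\cM(B;b,G)\ll B^{\theta+\ep}$. A limit of admissible numbers is admissible. The following is our main estimate.

\begin{proposition}\label{key}
\emph{(i)} The number $ry(d/r)/k$ is admissible at every $b$.

\emph{(ii)} Suppose that $k=2$, that $\Nm L$ is in general position, and that (\ref{cond2}) holds. Then some number $\theta<r$ is admissible at every $b$.
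\end{proposition}

We shall apply it through the next lemma.

\begin{lemma}\label{ideals}
Suppose that $\theta$ is admissible at every $b$, and put $\Theta=\max\{\theta,r-1\}$. Then there are $O(B^{\Theta+\ep})$ ideals $\fb$ of $\cO_K$ such that $\fb^k\mid L(\Bx)$ for some $\Bx\in\bZ^r$ with $0<|\Bx|\le B$.
\end{lemma}

\begin{proof}
We have $\fb\fc=(\beta)$ for some $\fc$ in a fixed finite set of ideals. By the unit theorem we may assume that $|\beta_i|\asymp(\Nm\fb)^{1/d}$ for all $i$. If $c_0$ is a fixed positive integer divisible by every $\fc^k$, then $L(c_0\Bx)=\alpha\beta^k$ with $\alpha\in\cO_K$. Write $(\Nm\fb)^{k/d}=B^v$, so that $0\le v\le1+o(1)$ and $|\alpha_i|\ll B^{1-v}$.

Fix a large integer $J$, and let $j$ be the integer with $Jv+\frac12\le j<Jv+\frac32$. For large $B$ we have $1\le j\le J+1$. Put $b=j/(k(J+2))$, and let $G$ be the polynomial supplied by admissibility at $b$. Then either $\beta\in\cM(B^{1+2/J};b,G)$ or $G(c_0\Bx)=0$. The first case gives $O(B^{(1+2/J)(\theta+\ep)})$ ideals. In the second there are $O(B^{r-1})$ points $\Bx$, and each gives $O(B^\ep)$ ideals.
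\end{proof}

\section{Geometry of numbers}\label{Geom}

In this section we assume Proposition \ref{key}. Under the hypotheses of any of the three theorems, Lemma \ref{ideals} then holds for each irreducible factor of $F$ with an exponent $r-1\le\Theta<r$. As in \cite{Gre}, we sort lattices by the length $M_\Lambda$ of a shortest non-zero vector. For a lattice $\Lambda\subset\bZ^r$ of full rank and $T=B/M_\Lambda$, we have
\begin{equation}\label{lattice}
\#\{\Bx\in\Lambda:0<|\Bx|\le B\}=\frac{(2B)^r}{\det\Lambda}+O\left(\min\{T^{r-1},T^r\}\right).
\end{equation}
For $T\ge1$ this is the usual lattice point estimate, and for $T<1$ it follows from Minkowski's theorem.

Write $F$ as a rational constant times a product of $u$ norm forms $\Nm L$. Let $\Delta_0$ be a positive integer divisible by the numerator and denominator of this constant, and, for each factor, by $\Nm\omega_1$ and the discriminant of $K$.

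\begin{lemma}\label{weak}
Fix one of the forms $L$, and let $H\ge1$. Consider the $\Bx\in\bZ^n$ with $|\Bx|\le B$ and $L(\Bx)\ne0$ such that $\fb^k\mid L(\Bx)$ for some ideal $\fb$ whose norm is square-free, prime to $\Delta_0$ and greater than $H$. There are $O(B^n/H+B^{n-r+\Theta+\ep})$ of them.
\end{lemma}

\begin{proof}
We may assume that $n=r$. The group $\cO_K/\fb^k$ is cyclic and generated by $\omega_1$, so the condition $\fb^k\mid L(\Bx)$ defines a lattice $\Lambda$ of determinant $(\Nm\fb)^k$. Only the lattices with $M_\Lambda\le B$ contribute. Their main terms in (\ref{lattice}) add up to $O(B^r/H)$. By Lemma \ref{ideals}, the error terms with $X/2<M_\Lambda\le X$ add up to $O(X^{\Theta+\ep}(B/X)^{r-1})$. We now sum over dyadic $X\le B$.
\end{proof}

We also need a form of Ekedahl's sieve \cite{Eke} with composite moduli.

\begin{lemma}\label{strong}
There are $O(B^{n+\ep}/H+B^{n-1+\ep})$ points $\Bx\in\bZ^n$ with $|\Bx|\le B$ such that some square-free $h>H$ divides $F(\Bx)$ and $\nabla F(\Bx)$. Moreover $\rho_F(h^k)\ll h^{nk-2+\ep}$ for square-free $h$.
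\end{lemma}

\begin{proof}
After a unimodular change of variables, $x_1^{\deg F}$ occurs in $F$. The resultant $R(x_2,\dots,x_n)$ of $F$ and $\partial F/\partial x_1$ is a non-zero polynomial, and it vanishes at $O(B^{n-1})$ of the points $\Bx$. For any other choice of $x_2,\dots,x_n$ we have $h\mid R\ne0$. This leaves $O(B^\ep)$ values of $h$, and $O(B^\ep)$ classes for $x_1$ modulo $h$. The first assertion follows.

Modulo a prime $p$, the polynomials $F$ and $\partial F/\partial x_1$ have $O(p^{n-2})$ common zeros. Each of the $O(p^{n-1})$ other zeros of $F$ lifts to $p^{n-1}$ zeros modulo $p^2$. Hence $\rho_F(p^k)p^{-nk}\le\rho_F(p^2)p^{-2n}\ll p^{-2}$, and $\rho_F$ is multiplicative.
\end{proof}

Suppose that $p^k\mid F(\Bx)$, while $p$ divides neither $\Delta_0$ nor $\nabla F(\Bx)$. Modulo a prime above $p$ in the splitting field, only one linear factor of $F$ can vanish at $\Bx$. So just one of the numbers $L(\Bx)$ has a prime factor $\mathfrak p$ above $p$, this $\mathfrak p$ is unique and has norm $p$, and $\mathfrak p^k\mid L(\Bx)$. Thus any square-free $h$ with $h^k\mid F(\Bx)\ne0$ factors as
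\begin{equation}\label{split} h=h'h_0h_1\cdots h_u.\end{equation}
Here $h'\mid\Delta_0$, the number $h_0$ divides $F(\Bx)$ and $\nabla F(\Bx)$, and $h_1,\dots,h_u$ are norms of ideals as in Lemma \ref{weak}, one for each factor.

\begin{proof}[Proof of Theorems \ref{MT1} and \ref{MT2}]
We have
\begin{equation}\label{mobius} N_{F,k}(B)=\sum_{h\ge1}\mu(h)\,\#\{\Bx:|\Bx|\le B,\ h^k\mid F(\Bx)\ne0\}.\end{equation}
For square-free $h\le B^{1/k}$ the cardinality is $(2B)^n\rho_F(h^k)h^{-nk}+O(B^{n-1}h^{k-2+\ep})$. These terms therefore give $C_{F,k}(2B)^n+O(B^{n-1/k+\ep})$. If $h>B^{1/k}$, then one of $h_0,\dots,h_u$ in (\ref{split}) is $\gg B^{1/(k(u+1))}$. By Lemmas \ref{weak} and \ref{strong}, only $O(B^{n-2\delta})$ points $\Bx$ admit such an $h$, for some $\delta>0$. Each of them admits $O(B^\ep)$ values of $h$, and (\ref{asym}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT3}]
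Now $u=1$, $r=n$ and $\Theta=\max\{ny(d/n)/k,\,n-1\}$, and $F(\Bx)\ne0$ for $\Bx\ne\mathbf 0$. For square-free $h$, let $M(h)$ be the least length of a non-zero $\Bx$ with $h^k\mid F(\Bx)$. Then $h^k\ll M(h)^d$. We claim that
\begin{equation}\label{Mh} \#\{h:M(h)\le X\}\ll X^{\Theta+\ep}.\end{equation}
Indeed, there are $O(X^2)$ products (\ref{split}) with $h_0,h_1\le X$, and $2\le\Theta$. For the other $h$, Lemmas \ref{weak} and \ref{strong} with $B=H=X$ leave $O(X^{\Theta+\ep})$ possible points $\Bx$, each giving $O(X^\ep)$ values of $h$.

For every prime $p$, the set $\{\Bx:p^k\mid F(\Bx)\}$ is a union of $O(1)$ lattices, each defined by the divisibility of $L(\Bx)$ by an ideal. By inclusion and exclusion, the indicator function of $\{\Bx:h^k\mid F(\Bx)\}$ is a signed sum of $O(h^\ep)$ indicator functions of lattices contained in that set. These have $M_\Lambda\ge M(h)$. By (\ref{lattice}), the cardinality in (\ref{mobius}) is thus
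\[(2B)^n\frac{\rho_F(h^k)}{h^{nk}}+O\left(h^\ep\min\left\{\frac{B^{n-1}}{M(h)^{n-1}},\frac{B^n}{M(h)^n}\right\}\right)\]
for every square-free $h$. Since $n-1\le\Theta<n$, the bound (\ref{Mh}) shows that the error terms have sum $O(B^{\Theta+\ep})$.
\end{proof}

\section{The determinant method}\label{Det}

Fix $b$. We regard a solution of (\ref{eq}), over any field, as a point $P=(\Bx,\alpha_1,\dots,\alpha_d,\beta_1,\dots,\beta_d)$ with $D=r+2d$ coordinates. We give each $\alpha_i$ the weight $a$ and each $\beta_i$ the weight $b$. The weight of a polynomial in these variables is the largest weight of its monomials. We abbreviate $E(\beta_1,\dots,\beta_d)$ to $E(\beta)$.

\begin{proposition}\label{det}
Let $\lambda_1,\dots,\lambda_d>0$ and $\nu\ge0$, and suppose that $\theta=\lambda_1+\dots+\lambda_d+r\nu$ is not admissible at $b$. Let $M$ be a number field containing the conjugates of $K$, and let $G\ne0$ be a polynomial over $M$. Then there exist a field $E\supset M$ and a solution $P$ of (\ref{eq}) over an extension of $E$, such that $E(\beta)$ has transcendence degree $m\ge1$ over $E$ and the following holds.

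Let $f_1,\dots,f_R\in M[\alpha,\beta]$ have weights $w_1,\dots,w_R$, and suppose that their values at $P$ are linearly independent over $E$. Let $0<z<1$, and put $\Pi(z)=\prod_{j\le m}(1-z^{\lambda_j})^{-1}$.
\begin{itemize}
\item[(a)] If the values span a space of dimension at most $h$ over $E(\beta)$, then
\[z^{w_1}+\dots+z^{w_R}\le h\,\Pi(z).\]
\item[(b)] Let $g-1$ be the transcendence degree over $E(\beta)$ of the projective point $(x_1:\dots:x_r)$. If $\nu>0$ and the $f_u$ are homogeneous of one common degree in $\alpha$, then
\[z^{w_1}+\dots+z^{w_R}\le(1-z^\nu)^{1-g}\,\Pi(z).\]
\end{itemize}
\end{proposition}

\begin{proof}
There exist $\ep>0$ and a sequence $B_i\to\infty$ with $\#\cM(B_i;b,G)\ge B_i^{\theta+\ep}$. Choosing one solution for each $\beta$ gives finite sets $\cS_i\subset\cO_M^D$.

\medskip
\emph{Step 1: the congruence conditions.} Fix a large integer $H>d$, and put $e_j=\lceil H\lambda_j\rceil$ and $e_0=\lceil H\nu\rceil$. Let $\cC$ be the set of $d\times d$ matrices with entries in $\{1,\dots,H\}$, and define $\eta$ by
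\[\eta^{-1}=H(H-d)\,\#\cC.\]
Let $\Bt\in\bZ^d$ be the coordinate vector of $\beta$ in an integral basis of $K$. For $C\in\cC$, let $\tau_{C,1},\dots,\tau_{C,d}$ be the entries of $C\Bt$. After passing to a subsequence we may choose, for each $i$, distinct primes $q_{l,C}\in[B_i^\eta,2B_i^\eta]$ for $1\le l\le i$ and $C\in\cC$. The \emph{$l$-th label} of a point of $\cS_i$ is an integer which encodes the residues
\begin{equation}\label{label}
\Bt\bmod q,\qquad \tau_{C,j}\bmod q^{e_j}\quad(1\le j\le d),\qquad \Bx\bmod q^{e_0}
\end{equation}
for all $C\in\cC$, where $q=q_{l,C}$. Any $H+D+1$ labels together take $O(B_i^{\theta'})$ values, where
\[\theta'=\frac{(H+D+1)(d+e_1+\dots+e_d+re_0)}{H(H-d)}.\]
We take $H$ so large that $\theta'<\theta+\ep$.

\medskip
\emph{Step 2: a generic point.} For each $i$, regard the field $M$ as a first-order structure with a constant for every element, an arbitrary total order on the underlying set, a predicate for $\cS_i$, and a function for each label (equal to zero where undefined). The language is countable. Below, $A$ denotes a set of at most $H+D+1$ positive integers, and the $A$-labels are those with $l\in A$.

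Fix $A$ and a formula whose parameters are the $A$-labels of a point. The points of $\cS_i$ have distinct coordinates $\beta_1$. So there are only $O(B_i^{\theta'})=o(\#\cS_i)$ points for which $\beta_1$ is the unique solution of the formula. By a diagonal argument we can choose $P_i\in\cS_i$ so that each of these countably many events fails for all large $i$.

Now take the ultraproduct along a non-principal ultrafilter, and write $B,\cS,P,q_{l,C}$ for the resulting objects. By construction, the coordinate $\beta_1$ of $P$ is not definable from the $A$-labels of $P$, for any $A$.

Let $\cO$ be the ring of those elements of the ultrapower of $\cO_M$ whose conjugates are bounded by some fixed power of $B$, and let $\bF$ be its field of fractions. Then $\cS\subset\cO^D$. For $q=q_{l,C}$, let $\cO_q\subset\bF$ be the ring of fractions whose denominator has norm prime to $q$. Since $q\ge B^\eta$, we have:
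\begin{equation}\label{unit}
\text{each element of $\bF^\times$ is a unit in $\cO_{q_{l,C}}$ for all but finitely many $l$.}
\end{equation}

Let $E_A$ be the field of elements of $\bF$ which are definable from the $A$-labels of $P$. The roots of a polynomial can be told apart by the order, so $E_A$ is algebraically closed in $\bF$. Hence $\beta_1$ is transcendental over $E_A$. Also the polynomials over $E_A$ which vanish at $P$ define a geometrically integral variety $Y_A$, which we view as a variety over $\bF$.

Let $\cS_A$ be the set of points of $\cS\cap Y_A$ with the same $A$-labels as $P$. We claim that $\cS_A$ is Zariski dense in $Y_A$. Consider the space of polynomials of degree at most some fixed bound which vanish on $\cS_A$. It is cut out by finitely many linear equations over $\bF$, and it is definable from the $A$-labels of $P$. Its reduced echelon basis therefore has coefficients in $E_A$. The basis elements vanish at $P\in\cS_A$, and so on $Y_A$. This proves the claim.

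\medskip
\emph{Step 3: a variety independent of the primes.} If $A\subset A'$ then $Y_{A'}\subset Y_A$. By Ramsey's theorem there is an infinite set $\Omega$ of positive integers such that $\dim Y_A$ depends only on $\#A$ for $A\subset\Omega$. The dimension lies between $0$ and $D$. So it is the same for $\#A=H'$ and $\#A=H'+1$, for some $H'$ with $H\le H'\le H+D$. By irreducibility, exchanging one element of an $H'$-element set $A\subset\Omega$ does not change $Y_A$. Thus all such sets give the same variety $Y$.

We fix one of them and let $E$ be its field. Then $P$ is a generic point of $Y$ over $E$, and $m\ge1$. The set $\cS_A$ is dense in $Y$ for \emph{every} $A\subset\Omega$ with $\#A=H'$.

\medskip
\emph{Step 4: the determinant.} We may scale the $f_u$ to have coefficients in $\cO_M$. In case (a) put $\Bv=\Bt$ and $m'=m$. In case (b) choose $j_0$ with $x_{j_0}(P)\ne0$, and put $\Bv=(\Bt,\Bx/x_{j_0})$, $m'=m+g-1$ and $h=1$. In both cases the $f_u(P)$ span a space of dimension at most $h$ over $E(\Bv(P))$. Put $\lambda_j'=\lambda_j$ for $j\le m$ and $\lambda_j'=\nu$ for $m<j\le m'$. Let $v_1\le v_2\le\cdots$ be the list of the numbers
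\[i_1\lambda_1'+\dots+i_{m'}\lambda_{m'}'\qquad(i_1,\dots,i_{m'}\in\bZ_{\ge0}),\]
each tuple being counted $h$ times. We shall prove that
\begin{equation}\label{major} v_1+\dots+v_R\le w_1+\dots+w_R.\end{equation}

After renumbering, there are identities $f_u=\sum_{s\le h'}\phi_{us}(\Bv)f_s$ on $Y$, where $h'\le h$ and the $\phi_{us}$ are rational functions over $E$ defined at $\Bv(P)$.

Call $C\in\cC$ \emph{good} if $\tau_{C,1}(P),\dots,\tau_{C,m}(P)$ are algebraically independent over $E$. The exterior product of their differentials is a non-zero polynomial of degree $m$ in the entries of $C$. So at least $(1-d/H)\#\cC$ matrices are good. For a good $C$, extend $\tau_{C,1},\dots,\tau_{C,m}$ by $m'-m$ of the ratios $x_j/x_{j_0}$ so as to obtain a transcendence basis of $E(\Bv(P))$ over $E$. Subtract from these functions their values at $P$, and call the results $\pi_1,\dots,\pi_{m'}$. As the characteristic is zero, there are polynomials in $\Bv$ over $E$, vanishing at $\Bv(P)$, which together with the $\pi_j$ have a non-zero Jacobian determinant at $\Bv(P)$.

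Only finitely many elements of $\bF^\times$ have appeared: the coefficients of these polynomials and rational functions, and the values at $P$ of the denominators and Jacobians. By (\ref{unit}) we can choose $A\subset\Omega$ with $\#A=H'$ so that all of them are units at every $q_{l,C}$ with $l\in A$. The $f_u$ are linearly independent on $Y$, and $\cS_A$ is dense. Hence there are $P^{(1)},\dots,P^{(R)}\in\cS_A$ with
\[\Delta=\det\big(f_u(P^{(s)})\big)_{u,s\le R}\ne0.\]

Let $q=q_{l,C}$ with $l\in A$ and $C$ good. By (\ref{label}), each $P'\in\cS_A$ satisfies
\[\Bv(P')\equiv\Bv(P)\pmod q,\qquad \pi_j(P')\equiv0\pmod{q^{\lceil H\lambda_j'\rceil}}.\]
The formal inverse function theorem over $\cO_q$ expresses $\Bv(P')$, and hence each $\phi_{us}(\Bv(P'))$, as a power series in the $\pi_j(P')$. The coefficients lie in $\cO_q$ and do not depend on $P'$, and the expansion is valid modulo any fixed power of $q$. So each row of our matrix is, modulo such a power, an $\cO_q$-linear combination of the rows of values of the functions $\pi_1^{i_1}\cdots\pi_{m'}^{i_{m'}}f_s$ with $s\le h'$. When we expand the determinant by multilinearity, only the terms with $R$ distinct functions survive. Hence $q$ divides $\Delta$ to order at least $H(v_1+\dots+v_R)$.

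The product of these primes $q$ is at least $B^{\eta(H-d)\#\cC}=B^{1/H}$. Thus the non-zero integer $\Delta\in\cO$ is divisible by a rational integer of size at least $B^{v_1+\dots+v_R}$. Every conjugate of $\Delta$ is $O(B^{w_1+\dots+w_R})$. Taking norms gives (\ref{major}).

Finally, arrange that $w_1\le\dots\le w_R$. The inequality (\ref{major}) applies to every initial segment of the family. By convexity,
\[z^{v_u}-z^{w_u}\ge z^{w_u}\log(1/z)\,(w_u-v_u).\]
The factors $z^{w_u}$ decrease with $u$, so partial summation gives $\sum_{u\le R}z^{w_u}\le\sum_{u\le R}z^{v_u}$. The last sum is at most $h\prod_{j\le m'}(1-z^{\lambda_j'})^{-1}$, as required.
\end{proof}

\section{Subspaces of maximal slope}\label{Slope}

To apply Proposition \ref{det}(a) we need many polynomials which are independent over $E$ but span a small space over $E(\beta)$.

Let $I\subset\{1,\dots,d\}$ have $m$ elements. For $\Bj\in\bZ^I$ put
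\[\beta^\Bj=\prod_{i\in I}\beta_i^{j_i},\qquad \Sigma\Bj=\sum_{i\in I}j_i,\qquad L_\Bj=\prod_{i\in I}L_i^{\max\{0,\lceil-j_i/k\rceil\}}.\]
Let $S_s$ be the space of forms of degree $s$ in variables $\BX=(X_1,\dots,X_r)$, and let $S_{s,\Bj}$ be the subspace of multiples of $L_\Bj$. We use the same notation over any field of scalars.

On solutions of (\ref{eq}), the products $L_\Bj(\Bx)\beta^\Bj$ are exactly the monomials in $\alpha_i,\beta_i$ $(i\in I)$ which are divisible by no $\alpha_i\beta_i^k$. Also each $x_j$ is a linear combination of $\alpha_1\beta_1^k,\dots,\alpha_d\beta_d^k$. So for $\phi\in S_{s,\Bj}$, the function $\phi(\Bx)\beta^\Bj$ is a polynomial in $\alpha,\beta$ of weight $s+b\Sigma\Bj$, homogeneous of degree $s$ in $\alpha$. The same description shows that for $\sigma>0$,
\begin{equation}\label{series}
\sum_{s,\Bj}\dim S_{s,\Bj}\;z^{(1+\sigma)s+b\Sigma\Bj}=\left(\frac{1-z^{1+\sigma}}{(1-z^{a+\sigma})(1-z^b)}\right)^m\frac1{(1-z^{1+\sigma})^r}.
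\end{equation}
We shall often replace $\sigma$ by $\zeta=a/(a+\sigma)\in(0,1)$, so that
\begin{equation}\label{zeta}
1-\zeta=\frac{\sigma}{a+\sigma},\qquad 1+\kappa\zeta=\frac{1+\sigma}{a+\sigma}.
\end{equation}

\begin{lemma}\label{leading}
Let $\beta_I=(\beta_i)_{i\in I}$ be algebraically independent over $E$. Let $U$ be a finite-dimensional $E$-space, and let $\cN$ be an $E(\beta_I)$-subspace of $U\otimes E(\beta_I)$. Let $\cN^0\subset U$ consist of zero and the leading coefficients, in lexicographic order, of the Laurent polynomials in $\cN$. Then $\cN^0$ is a subspace with $\dim_E\cN^0=\dim_{E(\beta_I)}\cN$.

If for each $\Bj$ we choose vectors $\phi\in U$ which are independent modulo $\cN^0$, then all the products $\phi\beta^\Bj$ together are $E$-linearly independent modulo $\cN$.
\end{lemma}

\begin{proof}
The set $\cN^0$ is a subspace because $\cN$ is stable under multiplication by monomials. The last assertion follows by looking at the leading coefficient of a relation. Applied to a complement of $\cN^0$, it gives $\dim\cN\le\dim\cN^0$. Conversely, Laurent polynomials with independent leading coefficients are independent over $E(\beta_I)$.
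\end{proof}

For real $t\ge0$ define
\[\Psi(t)=\max_{0\le\zeta\le1}(1-\zeta)^r(1+\kappa\zeta)^{t-r}.\]

\begin{lemma}\label{slope}
Let $\lambda_1,\dots,\lambda_d>0$ satisfy $\prod_{j\le m}(b/\lambda_j)<\Psi(m)$ for $1\le m\le d$. Then $\lambda_1+\dots+\lambda_d$ is admissible at $b$.
\end{lemma}

\begin{proof}
Fix a non-empty set $I$, with $m$ elements. For a subspace $U\subset S_s$ put
\[\Phi(U)=\sum_{\Bj}\dim(U\cap S_{s,\Bj})\,z^{s+b\Sigma\Bj}.\]
The left side of (\ref{series}) is $\sum_sz^{\sigma s}\Phi(S_s)$, while $\sum_sz^{\sigma s}\dim S_s=(1-z^\sigma)^{-r}$. By (\ref{zeta}), the ratio of these two sums is asymptotic to
\[(1-z)^{-m}b^{-m}(1-\zeta)^r(1+\kappa\zeta)^{m-r}\]
as $z\to1$. On the other hand $\Pi(z)\sim(1-z)^{-m}\prod_{j\le m}\lambda_j^{-1}$. So we can fix $\sigma$, then $z$, and then $s$, in such a way that $\Phi(S_s)>\Pi(z)\dim S_s$.

Only finitely many distinct subspaces $S_{s,\Bj}$ occur, so $\Phi$ takes finitely many values. Let $U_I\ne0$ be a subspace of $S_s$ over $\overline\bQ$ for which the slope $\Phi(U)/\dim U$ takes its maximal value $\mu_I$. Then $\mu_I>\Pi(z)$. Lower bounds for the numbers $\dim(U\cap S_{s,\Bj})$ define closed subvarieties of Grassmannians. By the Nullstellensatz, the inequality $\Phi(U)\le\mu_I\dim U$ therefore persists over every extension of $\overline\bQ$.

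Do this for every $I$. Let $M$ be a number field over which all the $L_i$ and $U_I$ are defined, and which contains the conjugates of $K$. Let $G$ be a product of non-zero forms over $M$, one from each $U_I$. Suppose that the lemma is false, and apply Proposition \ref{det} with $\nu=0$. Choose $I$ so that $\beta_I$ is a transcendence basis of $E(\beta)$ over $E$. Let $\cN$ be the kernel of evaluation at $\Bx$ on $U_I\otimes E(\beta_I)$, and let $h$ be its codimension. Since $G(\Bx)\ne0$, we have $h\ge1$.

For each $\Bj$ choose a maximal set of forms $\phi\in U_I\cap S_{s,\Bj}$, defined over $M$, which are independent modulo $\cN^0$. By Lemma \ref{leading} the values $\phi(\Bx)\beta^\Bj$ are independent over $E$. They span a space of dimension at most $h$ over $E(\beta)$. Proposition \ref{det}(a), applied to finite subfamilies, gives
\[h\,\Pi(z)\ge\Phi(U_I)-\Phi(\cN^0)\ge\mu_I(\dim U_I-\dim\cN^0)=\mu_Ih.\]
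This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(i)]
Put $c=d/r$ and $t_1=r(1+1/\kappa)$. For $t\le t_1$ the maximum in $\Psi(t)$ is at $\zeta=0$, and for $t\ge t_1$ it is where $1+\kappa\zeta=(1+\kappa)(t-r)/t$. It follows that
\[\log\Psi(m)=\int_0^m\log\frac b{\ell(t)}\,dt,\qquad\text{where}\quad
\ell(t)=\begin{cases}b&\text{if }t\le t_1,\\ abt/(t-r)&\text{if }t\ge t_1.\end{cases}\]
By Jensen's inequality, Lemma \ref{slope} applies to $\lambda_j=\ep+\int_{j-1}^j\ell(t)\,dt$. Hence $\theta_0(b)=\int_0^d\ell(t)\,dt$ is admissible at $b$. If $d\le t_1$ then $\theta_0(b)=bd\le r/k$, which suffices. Otherwise
\begin{equation}\label{theta0}
\frac{k\theta_0(b)}{r}=1+\frac{\kappa}{(1+\kappa)^2}\left(c-1-\frac1\kappa+\log\big(\kappa(c-1)\big)\right).
\end{equation}
This is at most a given number $y>1$ if and only if
\begin{equation}\label{ky}
c+\log(c-1)\le2y-1+(y-1)\kappa+\frac y\kappa-\log\kappa.
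\end{equation}
The right side is least at $\kappa=y/(y-1)$, where it equals the left side of (\ref{ydef}). So (\ref{ky}) holds for all $\kappa$ when $y=y(c)$.
\end{proof}

Theorems \ref{MT1} and \ref{MT3} are now proved.

\section{Forms in general position}\label{General}

From now on any $r$ of $L_1,\dots,L_d$ are linearly independent. This lets us profit from the variables $\alpha_j$ with $j\notin I$.

\begin{lemma}\label{gp}
In the situation of Proposition \ref{det}, put
\[Q=\prod_{j\le m}\frac b{\lambda_j},\qquad N=\min\{m-r+g-1,\ d-r\}.\]
Then $Q\ge1$. If $m\ge r$, then
\begin{equation}\label{gp1} Q\ge(1-\zeta)^g(1+\kappa\zeta)^N\qquad(0<\zeta<1),\end{equation}
and if in addition $\nu>0$, then
\begin{equation}\label{gp2} Q\ge\sigma\nu^{g-1}(a+\sigma)^{-g-N}\qquad(\sigma>0).\end{equation}
\end{lemma}

\begin{proof}
Let $\beta_I$ be a transcendence basis of $E(\beta)$ over $E$. Applying Proposition \ref{det}(a) to the monomials in $\beta_I$, with $h=1$ and $z\to1$, gives $Q\ge1$. Now suppose that $m\ge r$, so that $N\ge0$.

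Fix $\sigma>0$, and let $w'$ be the weight obtained on replacing $a$ by $a+\sigma$. Map polynomials in $\alpha,\beta$ over $E$ to $E(\beta)[\BX]$ by $\alpha_i\mapsto L_i(\BX)\beta_i^{-k}$. For a homogeneous ideal $\fA$ of $E(\beta)[\BX]$, let $Z(\fA)$ be the supremum of $\sum_fz^{w'(f)}$ over finite families of polynomials $f$ whose images are $E$-linearly independent modulo $\fA$. Each $f$ may be exchanged in turn for one of its monomials, so it is enough to use monomials, and $Z(\fA)$ is finite. If a form $\phi$ is the image of $f$, then multiplication by $\phi$ identifies $E(\beta)[\BX]/(\fA:\phi)$ with $(\fA+(\phi))/\fA$. Hence
\begin{equation}\label{add} Z(\fA)\ge Z(\fA+(\phi))+z^{w'(f)}Z(\fA:\phi).\end{equation}
Every form becomes such an image after multiplication by an element of $E(\beta)^\times$.

Let $\fP$ be a homogeneous prime whose quotient ring has Krull dimension $g'\ge1$. Suppose that $L_j\in\fP$ for at least $N+r-m-g'+1$ indices $j\notin I$. We claim that
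\begin{equation}\label{claim}
\liminf_{z\to1}\,(1-z)^{m+g'}Z(\fP)\ge\frac{\deg\fP}{b^m(a+\sigma)^{g'}}\left(\frac{1+\sigma}{a+\sigma}\right)^N.
\end{equation}

Suppose first that $g'=1$. The quotient of $E(\beta_I)[\BX]$ by $\fP\cap E(\beta_I)[\BX]$ has a bounded Hilbert function, which is eventually at least $\deg\fP$. Apply Lemma \ref{leading} in each degree. The leading coefficients form a homogeneous ideal $\fA^0\subset E[\BX]$ with the same Hilbert function. It contains each $L_j$ that lies in $\fP$, and
\begin{equation}\label{base}
Z(\fP)\ge\sum_{s,\Bj}\dim\big(S_{s,\Bj}/(S_{s,\Bj}\cap\fA^0)\big)\,z^{(1+\sigma)s+b\Sigma\Bj}.
\end{equation}
Extend scalars to $\overline E$ and take a graded prime filtration of $\overline E[\BX]/\fA^0$. At least $\deg\fP$ of its quotients are shifted coordinate rings of projective points, not necessarily distinct, on the zero set of $\fA^0$. Multiplication by $L_\Bj$ respects the filtration. So if $s-\deg L_\Bj$ is at least some constant $s_0$, the dimension in (\ref{base}) is at least the number of these points at which $L_\Bj\ne0$.

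Consider one such point, and let $p$ be the number of $i\in I$ for which $L_i$ does not vanish there. At most $r-1$ of $L_1,\dots,L_d$ vanish there, and at least $N+r-m$ of those have index outside $I$. Hence $p\ge N+1$. As in (\ref{series}), the point contributes
\[z^{(1+\sigma)s_0}\frac{(1-z^{1+\sigma})^{p-1}}{(1-z^{a+\sigma})^p(1-z^b)^m}\]
to (\ref{base}). This proves (\ref{claim}) for $g'=1$.

For $g'\ge2$ we use induction. Choose $L_j\notin\fP$, with $j\notin I$ if possible. The form $L_j\beta_j^{-k}$ is the image of $\alpha_j$, so (\ref{add}) gives
\[(1-z^{a+\sigma})Z(\fP)\ge Z(\fP+(L_j)).\]
Apply (\ref{add}) along a graded prime filtration of the quotient by $\fP+(L_j)$. This bounds the right side below by $\sum_iz^{O(1)}Z(\fP_i)$, where the $\fP_i\supset\fP+(L_j)$ are primes of dimension $g'-1$ whose degrees add up to $\deg\fP$. Each $\fP_i$ satisfies the hypothesis of the claim. This is clear if $j\notin I$. Otherwise $\fP_i$ contains all $d-m$ forms with index outside $I$, and $d-m\ge N+r-m-g'+2$. So (\ref{claim}) follows.

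Now let $\fP$ be generated by the forms over $E(\beta)$ which vanish at $\Bx$. Then $g'=g$, and the hypothesis of the claim is empty. Let $h(s)$ be the Hilbert function of the quotient. Monomials of degree $s$ in $\alpha$ which are independent modulo $\fP$ have $E$-linearly independent values at $P$. These values span a space of dimension at most $h(s)$ over $E(\beta)$. The two parts of Proposition \ref{det} therefore give
\[Z(\fP)\le\Pi(z)\sum_sh(s)z^{\sigma s},\qquad Z(\fP)\le\frac{\Pi(z)}{(1-z^\sigma)(1-z^\nu)^{g-1}}.\]
We have $\sum_sh(s)z^{\sigma s}\sim\sigma^{-g}(1-z)^{-g}\deg\fP$. Comparison with (\ref{claim}) gives (\ref{gp1}) and (\ref{gp2}).
\end{proof}

\begin{lemma}\label{profile}
Let $d^*\ge d$, $m^*\ge r$, $\nu\ge0$, $\gamma>1$ and $1\le\Gamma\le e\sqrt\gamma$. Suppose that whenever $m\ge r$, the conclusions of Lemma \ref{gp} imply that
\begin{equation}\label{need} Q\ge\min\left\{\gamma^{m-m^*},\ \gamma^{d^*-m^*}\Gamma^{d-d^*}\right\}.\end{equation}
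Then $r\nu+b\big(m^*+(d^*-m^*)/\gamma\big)$ is admissible at $b$.
\end{lemma}

\begin{proof}
Put $m_0=m^*+(d^*-d)/(\gamma-1)$. The inequality $(\gamma+1)\log\gamma\ge2(\gamma-1)$ gives $\Gamma\le\gamma^{\gamma/(\gamma-1)}$, so the second term in (\ref{need}) is at least $\gamma^{d-m_0}$. Hence $Q\ge\gamma^{\max\{0,m-m_0\}}$ for every $m$.

Let $\ell(t)=b$ for $t\le m_0$ and $\ell(t)=b/\gamma$ for $t>m_0$, and take $\lambda_j=\ep+\int_{j-1}^j\ell(t)\,dt$. By Jensen's inequality $Q<\gamma^{\max\{0,m-m_0\}}$ for all $m\ge1$. So $r\nu+\sum_j\lambda_j$ must be admissible. Finally,
\[\int_0^d\ell(t)\,dt\le b\big(m_0+(d-m_0)/\gamma\big)=b\big(m^*+(d^*-m^*)/\gamma\big).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(ii)]
We have $k=2$ and $1/b=2+2/\kappa$. By (\ref{theta0}) and (\ref{ky}), the admissible number $\theta_0(b)$ is less than $r$ whenever
\begin{equation}\label{chi} c+\log(c-1)<\chi(\kappa):=3+\kappa+2/\kappa-\log\kappa.\end{equation}
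The function $\chi$ decreases for $\kappa\le2$ and increases for $\kappa\ge2$. Also $\theta_0$ is continuous, and is at most $r/2+o(1)$ as $\kappa\to0$ or $\kappa\to\infty$. So it suffices to treat a compact interval of values of $\kappa$ which contains $2$, and at whose endpoints (\ref{chi}) holds.

Suppose that $1<\gamma,\Gamma<1+\kappa$. When $N=m-r+g-1$ we use (\ref{gp1}) with $1+\kappa\zeta=\gamma$, and when $N=d-r$ we use it with $1+\kappa\zeta=\Gamma$. Since $1\le g\le r$, we see that (\ref{need}) follows from the two inequalities
\begin{gather}
\left(1-\frac{(\gamma-1)(\gamma-\kappa)}{\kappa}\right)^g>\gamma^{r+1-m^*}\qquad(1\le g\le r),\label{I}\\
\left(\frac{1+\kappa-\Gamma}{\kappa}\right)^r\Gamma^{d^*-r}>\gamma^{d^*-m^*}.\label{II}
\end{gather}
In the first two cases below we take $\nu=0$, and verify these with parameters for which $b(m^*+(d^*-m^*)/\gamma)=r$. The inequalities are strict and $\kappa$ lies in a compact interval. So we may decrease $m^*$ by a small fixed amount, and Lemma \ref{profile} then gives an admissible $\theta<r$ which is uniform in $\kappa$.

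\medskip
\emph{Case 1: $d<13r/3$.} If $r\le3$ then $d\le4r$, and part (i) applies. Let $r\ge4$. We have $c+\log(c-1)<5.538$, while $\chi(1.34)>5.539$ and $\chi(3)>5.56$. So we may assume that $1.34\le\kappa\le3$. Take
\[d^*=\frac{13r-1}3,\quad m^*=r+1,\quad \gamma=\frac{(10r-4)\kappa}{3r(\kappa+2)-3\kappa},\quad \Gamma=\frac{10(1+\kappa)}{13}.\]
Since $\kappa>4/3$ we have $\gamma<\kappa$, which gives (\ref{I}). Put $\gamma_0=10\kappa/(3\kappa+6)$, so that $4/3<\gamma_0\le2$. Then
\[0<\frac{10r-4}{3}\left(\frac\gamma{\gamma_0}-1\right)=\frac{r-2/5}{r-3\gamma_0/10}\left(\gamma_0-\frac43\right)\le\frac{18}{17}\left(\gamma_0-\frac43\right).\]
In particular $\Gamma\le40/13<e\sqrt\gamma$. The logarithm of the ratio of the two sides of (\ref{II}) is at least $r\eta_1(\kappa)-\eta_2(\kappa)$, where
\begin{align*}
\eta_1(\kappa)&=\frac{13}3\log\frac{3(1+\kappa)}{13\kappa}+\frac{10}3\log(\kappa+2),\\
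\eta_2(\kappa)&=\frac{18}{17}\left(\gamma_0-\frac43\right)-\frac43\log\gamma_0+\frac13\log\Gamma.
\end{align*}
The function $\eta_1$ decreases up to the root $\kappa=1.7694\ldots$ of $10\kappa^2-3\kappa-26$, where it exceeds $0.01$, and increases afterwards. The function $\eta_2$ is increasing. Moreover
\[\eta_2(2.2)<-0.005,\qquad \eta_2(3)<0.16,\qquad \eta_1(2.2)>0.05.\]
So $r\eta_1>\eta_2$ both for $\kappa\le2.2$ and for $\kappa\ge2.2$. This proves (\ref{II}).

\medskip
For the rest of the proof $d\le d^*=22r/5$ and $r$ is large. Now $c+\log(c-1)<5.624$, while $\chi(5/4)>5.626$ and $\chi(16/5)>5.66$. So we may assume that $5/4\le\kappa\le16/5$.

\medskip
\emph{Case 2: $5/4\le\kappa\le7/5$.} Take
\[m^*=\frac{11r}{10},\qquad \gamma=\frac{33\kappa}{9\kappa+20},\qquad \Gamma=\frac{17(1+\kappa)}{22}<e.\]
Then $1.32\le\gamma<1.418$ and $0<\gamma-\kappa\le0.07$. So the expression in brackets in (\ref{I}) exceeds $0.976$, while $\gamma^{1/10}>1.028$. As $0.976\times1.028>1$, the inequality (\ref{I}) holds for large $r$. The inequality (\ref{II}) says that
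\[\log\frac{5(1+\kappa)}{22\kappa}+3.4\log\Gamma-3.3\log\gamma>0.\]
The derivative of the left side is $4.4/(1+\kappa)-4.3/\kappa+29.7/(9\kappa+20)$, which is negative on our interval. Its value at $\kappa=7/5$ exceeds $0.006$. This proves (\ref{II}).

\medskip
\emph{Case 3: $7/5\le\kappa\le16/5$.} Here $5/21\le a\le5/12$, and it pays to localize $\Bx$ as well. Take
\[\nu=a^2,\qquad \Gamma=1/a,\qquad \gamma=\Gamma^{12/17}.\]
Then $\Gamma\le e\sqrt\gamma$, because $\Gamma\le4.2<e^{17/11}$. Apply (\ref{gp2}) with $\sigma=1/r$. Since $g+N\le d\le5r$ and $N-g\ge\min\{m-r-1,d-2r\}$, we find for $m\ge r$ that
\[rQ\gg\Gamma^{N-g}\gg\min\left\{\gamma^{m-r},\ \gamma^{d^*-r}\Gamma^{d-d^*}\right\},\]
with absolute implied constants. Thus (\ref{need}) holds with $m^*=r+O(\log r)$. By Lemma \ref{profile}, the number $rT(a)+O(\log r)$ is admissible, where
\[T(a)=a^2+\frac{1-a}2\left(1+\frac{17}5a^{12/17}\right).\]
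The derivative $T'(a)=2a-0.5+a^{-5/17}(1.2-2.9a)$ is at least $0.7-0.9a$ for $a\le12/29$, and exceeds $0.3$ for $12/29\le a\le5/12$. Hence
\[T(a)\le T(5/12)=\frac{67}{144}+\frac{119}{120}\left(\frac5{12}\right)^{12/17}<0.9999,\]
as $(5/12)^{12/17}=0.53903\ldots$. So we obtain an admissible $\theta<r$ once $r$ exceeds an absolute constant. This finishes the proof of Proposition \ref{key}, and with it that of Theorem \ref{MT2}.
\end{proof}

\end{document}
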